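\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\M}{\overline{\MM}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\nc}{\mathbb{C}}
\newcommand{\nq}{\mathbb{Q}}
\newcommand{\nz}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{nota}{Notation}
\newtheorem*{rem}{Remark}

\begin{document}
\addtocounter{section}{-1}

\title[Intersection Numbers in Higher Genus]
{Intersection Numbers on the Moduli Spaces of Stable Maps in Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

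\begin{abstract}
Let $V$ be any smooth, projective variety. We prove that the intersection
numbers of the $\psi$ and $\kappa$ classes on the moduli spaces of stable maps
to $V$ of genus at most $g$ are determined by the primary Gromov--Witten
invariants of $V\times S$, where $S$ is the plane blown up at $\max(1,2g-4)$
points. This is an all-genus form of a genus $0$ theorem of Kabanov and
Kimura. The argument applies to every cohomological field theory with flat
identity. In that generality $S$ cannot be replaced by a point, by curves, or
by any variety independent of $g$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\M_{g,n}(V,\beta)$ of stable maps to a smooth, projective
variety $V$ carries classes pulled back from $V$, the $\psi$ classes, and the
$\kappa$ classes. Integrals of classes of the first kind alone are the
\emph{primary} Gromov--Witten invariants. Kabanov and Kimura \cite{KK1}
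introduced the $\kappa$ classes and showed that they deform quantum cohomology
in a family of cohomological field theories. They proved that, for convex $V$
and in genus $0$, the primary invariants determine the intersection numbers of
all three kinds of classes.

Their family of theories was extended to all $V$ and all genera in \cite{KK2}.
Less is known about reconstruction from primary invariants. It holds for all
$V$ in genus $0$ and $1$, where the $\psi$ classes on $\M_{g,n}$ are
combinations of boundary divisors \cite{KM,KK2}. It holds in all genera if the
quantum cohomology is semisimple \cite{Gi,Te}. In general, the topological
recursion relations leave some $\psi$ integrals undetermined already in genus
$2$ \cite{Ge}. Following \cite{Io,FP}, Clader, Janda, Wang and Zakharov
\cite{CJWZ} reduced the integrals of genus $g>0$ to those of total degree less
than $g$ in the $\psi$ classes. The Virasoro constraints, a proof of which has
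recently been posted \cite{Vir}, give further relations. We do not use them.

In this paper we eliminate all of the $\psi$ and $\kappa$ classes, in every
genus and for every $V$, at the cost of two extra dimensions. Let $S_k$ be the
plane blown up at $k\ge\max(1,2g-4)$ points. We prove that the primary
invariants of $V\times S_k$ of genus at most $g$ determine all of the
intersection numbers of $V$ of genus at most $g$ (Thm.~\ref{main}). In
particular, for the variety $V\times S_k$ the theorem of Kabanov and Kimura
holds without change up to genus $g$.

The reason is that the Gromov--Witten classes of this one surface span the
tautological cohomology of $\M_{g,n}$ modulo the boundary, for all $n$. We
prove this by letting the Novikov variable of one exceptional curve tend to
infinity, so that a single term of the Givental--Teleman formula dominates. We
then differentiate this term in suitable directions to isolate a monomial in
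the $\psi$ and $\kappa$ classes. The relations of \cite{CJWZ} ensure that the
error terms remain small enough.

Kontsevich and Manin \cite{KM} pointed out that a cohomological field theory
is not determined by its primary correlators, so an argument valid for all
such theories needs some auxiliary factor. We show that two is the least
possible dimension of this factor, and that $k$ must grow at least like
$\sqrt g$ (Thm.~\ref{sharp}). Two questions remain open. We do not determine
the growth of the least admissible $k$. We also do not decide whether the
factor can be omitted for the theories which come from varieties.

Several of the ideas have earlier sources. The exchange of $\psi$ classes for
tangency conditions in relative Gromov--Witten theory appears in \cite{FP,MP}.
The limit which splits off the exceptional idempotent is due to Bayer
\cite{Ba} (see also \cite{MX}). Lem.~\ref{position} is in the spirit of Heu's
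work \cite{He} on subbundles along isomonodromic deformations. The examples in
Thm.~\ref{sharp} use a construction of Pandharipande and Zvonkine \cite{PZ}.

The first section fixes the notation for Gromov--Witten classes. The second
reduces the problem to short monomials on the moduli spaces of curves. The
third describes the cohomological field theories of rational surfaces, and the
fourth proves the spanning theorem. The fifth contains the reconstruction
theorem, its sharpness, and an example.

\section{Gromov--Witten Classes}
\label{classes}

In this section we recall the structures used throughout the paper. Cohomology
has complex coefficients, and $\pi$ always denotes a morphism which forgets
the last one or several marked points.

\begin{df}
A \emph{cohomological field theory} (CohFT) on a $\nz_2$-graded vector space
$\HH$ with an even, symmetric, nondegenerate pairing $\eta$ is a collection of
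even linear maps $\Omega_{g,n}:\HH^{\otimes n}\to H^\bullet(\M_{g,n})$,
$2g-2+n>0$. They are equivariant under permutations, and the pull back of
$\Omega_{g,n}$ under a gluing morphism is obtained from the maps on the
factors by contraction with $\eta^{-1}$. An element $\one$ is a \emph{flat
identity} if $\Omega_{g,n+1}(\ldots,\one)=\pi^*\Omega_{g,n}(\ldots)$ and
$\Omega_{0,3}(\,\cdot\,,\,\cdot\,,\one)=\eta$.
\end{df}

Let $B(V)\subset H_2(V,\nz)$ be the semigroup of effective classes. Pushing
$\prod\ev_i^*\gamma_i\cap[\M_{g,n}(V,\beta)]^{\mathrm{vir}}$ forward to
$\M_{g,n}$ gives the \emph{Gromov--Witten class}
$I^V_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)$. Its real degree is
\begin{equation}\label{degree}
\sum_i|\gamma_i|+2(g-1)\dim V-2\,c_1(V)\cdot\beta,
\end{equation}
and its integral is a primary invariant. The sums
$\sum_\beta q^\beta I^V_{g,n,\beta}$ form a CohFT with flat identity over the
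Novikov ring \cite{Be1}. If $S$ is a rational surface, the product formula
\cite{Be2} states that
\begin{equation}\label{product}
I^{V\times S}_{g,n,(\beta,\beta')}
(\gamma_1\otimes\alpha_1,\ldots,\gamma_n\otimes\alpha_n)
=I^V_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)\,
I^S_{g,n,\beta'}(\alpha_1,\ldots,\alpha_n).
\end{equation}

\begin{df}
Let $\Omega$ be a CohFT and $Y$ a smooth, projective variety. The
\emph{primary correlators of $\Omega\otimes Y$} are the numbers
\[
\int_{\M_{g,n}}\Omega_{g,n}(\gamma_1,\ldots,\gamma_n)\,
I^Y_{g,n,\beta}(\alpha_1,\ldots,\alpha_n).
\]
\end{df}

\section{Tautological Classes}
\label{taut}

In this section we collect two reductions, both essentially known.

\begin{df}
The class $\psi_i$ on $\M_{g,n}(V,\beta)$ is the first Chern class of the
cotangent line at the $i$-th marked point. Following \cite{KK1,KK2}, put
$\kappa_a(\gamma)=\pi_*(\psi_{n+1}^{a+1}\ev_{n+1}^*\gamma)$ for $a\ge-1$. The
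\emph{intersection numbers of $V$} are the integrals over the virtual classes
of the monomials in $\ev_i^*\gamma$, $\psi_i$ and $\kappa_a(\gamma)$.
\end{df}

On $\M_{g,n}$ we write $\kappa_a=\kappa_a(\one)$ and use only $a\ge1$. The
tautological cohomology $R_{g,n}\subset H^\bullet(\M_{g,n})$ is spanned by the
push forwards, under the gluing morphisms of stable graphs, of monomials in
the $\psi$ and $\kappa$ classes of the vertices. We grade it by complex
degree. Let $\dd R_{g,n}$ be the span of those generators whose graph has an
edge. The \emph{tautological correlators} of a CohFT are the numbers
$\int_{\M_{g,n}}\Omega_{g,n}(\gamma_1,\ldots,\gamma_n)\,\tau$ with
$\tau\in R_{g,n}$.

\begin{lm}\label{reduce}
The intersection numbers of $V$ of genus at most $g$ are determined by the
tautological correlators of its Gromov--Witten classes of genus at most $g$.
\end{lm}

\begin{proof}
The integral of $\kappa_a(\gamma)\,Q$ equals the integral of
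$\psi_{n+1}^{a+1}\ev_{n+1}^*\gamma\cdot\pi^*Q$ with one more marked point.
The classes $\ev_i^*\gamma'$ and $\kappa_{-1}(\gamma')$ are compatible with
$\pi^*$. For $b\ge0$ one has
\[
\pi^*\kappa_b(\gamma')=\kappa_b(\gamma')-\psi_{n+1}^b\ev_{n+1}^*\gamma',
\qquad
\pi^*\psi_i^{b+1}=\psi_i^{b+1}-D_i\,\pi^*\psi_i^{b},
\]
where $D_i$ is the $i$-th section (cf.~\cite[Sec.~5.2]{KK1}). The terms
containing some $D_i$ are integrals over $\M_{g,n}(V,\beta)$. Every term
obtained has fewer $\kappa$ factors, so induction removes all of them.

The recursion of Kontsevich and Manin \cite[Thm.~1.2, Prop.~1.5.1]{KM}
expresses the remaining numbers through integrals of Gromov--Witten classes of
no larger genus against monomials in the $\psi$ classes of the moduli spaces
of curves.
\end{proof}

The \emph{length} of a monomial in the $\psi$ and $\kappa$ classes on
$\M_{g,n}$ is the number of its $\kappa$ factors. For the next lemma, compare
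\cite{KLLS}.

\begin{lm}\label{short}
If $g\ge1$, then the degree $\delta$ part of $R_{g,n}/\dd R_{g,n}$ is spanned
by monomials whose length $\ell$ satisfies $\delta+\ell\le g-1$.
\end{lm}

\begin{proof}
Consider a monomial $\prod_j\psi_j^{a_j}\prod_{i=1}^\ell\kappa_{b_i}$ of
degree $\delta$ with $\delta+\ell\ge g$. Up to shorter monomials, it is the
push forward of $\prod_j\psi_j^{a_j}\prod_i\psi_{n+i}^{b_i+1}$ from
$\M_{g,n+\ell}$ \cite{AC}. By \cite[Thm.~1]{CJWZ}, a monomial of degree $g$ in
the $\psi$ classes is a combination of boundary strata decorated by $\psi$
classes only. The same then holds in degree $\delta+\ell$.

If such a stratum maps to the boundary of $\M_{g,n}$, its push forward lies in
$\dd R_{g,n}$. Otherwise its graph is a vertex of genus $g$ with rational
trees attached, each carrying at most one of the first $n$ marked points. The
push forward is then a multiple of that of a $\psi$ monomial on
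$\M_{g,n+\ell'}$ with $\ell'<\ell$. Forgetting a point raises the length by at
most one, so this is a combination of monomials of length less than $\ell$.
The lemma follows by induction on $\ell$.
\end{proof}

\section{Cohomological Field Theories of Rational Surfaces}
\label{surfaces}

In this section we describe the CohFT of the blow up $S=S_k$ of $\CP{2}$ at
$k\ge0$ general points, and prove that its idempotents are in general position
in a suitable sense.

\begin{nota}
Put $\HH=H^\bullet(S)$. Let $\eta$ be the Poincar\'e pairing and $P$ the class
of a point. Let $\OO$ be the domain of series
$\sum_{\beta\in B(S)}a_\beta\,q^\beta$ with $a_\beta\in\nc[t_0,t]$, and let
$K$ be an algebraic closure of its field of fractions. Define derivations by
\[
\dd_\one=\frac{\dd}{\dd t_0},\qquad \dd_P=\frac{\dd}{\dd t},\qquad
\dd_D(a_\beta q^\beta)=(D\cdot\beta)\,a_\beta q^\beta
\quad (D\in H^2(S)).
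\]
They extend uniquely to $K$, and $K$-linearity defines $\dd_\alpha$ for
$\alpha\in\HH\otimes K$. Derivations act on $\HH\otimes K$, on polynomials and
on power series through the coefficients.
\end{nota}

We consider the CohFT
\[
\Omega^S_{g,n}(\alpha_1,\ldots,\alpha_n)=\sum_{\beta,m}\frac{q^\beta t^m}{m!}\,
\pi_*I^S_{g,n+m,\beta}(\alpha_1,\ldots,\alpha_n,P,\ldots,P).
\]
Its product $\star$ is the big quantum product, and its Euler field is
$c=t_0\one+c_1(S)-tP$. For a basis of orthogonal idempotents $e_i$ of
$\HH\otimes K$ we write
\[
c=\sum_i u_ie_i,\qquad P=\sum_i p_ie_i,\qquad
\theta_i=\eta(e_i,e_i)\ne0,\qquad \dd_i=\dd_{e_i}.
\]
The values of $\eta$ on $\one$ and $P$ give
\begin{equation}\label{sums}
\sum_i\theta_i=0,\qquad \sum_i\theta_ip_i=1,\qquad \sum_i\theta_ip_i^2=0.
\end{equation}

\subsection{The Exceptional Idempotent}
Suppose that $k\ge1$. Let $E$ be the exceptional curve of $S\to S'=S_{k-1}$,
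and mark the objects belonging to $S'$ with a prime. Thus
$\HH=\HH'\oplus\nc E$, and each class in $B(S)$ is $\beta'+mE$ with
$\beta'\in B(S')$. Put $s=q^{-E}$. The series in which $m$ is bounded above
form a subring $\OO_0\subset\OO$. It embeds in $K'((s))$ compatibly with the
derivations, $\dd_E$ acting as $s\,\dd/\dd s$.

By \cite[Sec.~3]{GP}, the only class with $m>0$ which has a nonzero genus $0$
invariant is $E$, whose invariant is $1$, and the invariants with $m=0$ are
those of $S'$. Hence the structure constants of $\star$ lie in $\OO_0$. We
extend the embedding to the algebraic closures of the fields of fractions. It
still commutes with the derivations. In this way we regard every quantity
algebraic over $\OO_0$, and every identity between such quantities, over
$K'((s))$. The symbol $O(s^m)$ denotes an element of $s^mK'[[s]]$. Put
\[
\LL=\HH\otimes K'[[s]],\qquad \A=(\HH'\oplus\nc\,sE)\otimes K'[[s]],
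\]
so that $s\LL\subset\A\subset\LL$. The following is a quantitative form of
Bayer's argument \cite{Ba}.

\begin{lm}\label{limit}
The algebra $\HH\otimes K$ has a basis of orthogonal idempotents, and the
$u_i$ are distinct. If $k\ge1$, the idempotents $e_0,\ldots,e_{k+2}$ form a
basis of $\A$. They can be numbered so that
\[
u_0=-s^{-1}+O(1),\qquad p_0=O(1),\qquad \theta_0=-s^2+O(s^4),
\]
and so that $(u_j,p_j,\theta_j)=(u'_j,p'_j,\theta'_j)+O(s)$ for $j\ge1$.
\end{lm}

\begin{proof}
For $k=0$ it suffices to note that at $t=0$ the element $c$ has the three
distinct eigenvalues $t_0+3q^{1/3}$. Let $k\ge1$, and assume the first
assertion for $S'$. For $\alpha,\alpha'\in H^{>0}(S')$, the facts just
recalled give
\[
\alpha\star\alpha'\equiv\alpha\star'\alpha',\qquad E\star\alpha\equiv0,\qquad
E\star E\equiv s^{-1}E-P \pmod{s\LL}.
\]
Therefore $\A$ is a subring, $sE\star\alpha\in s\A$, and
$sE\star sE-sE\in s^2\A$. In $\A/s\A$ the idempotent $sE$ spans an ideal whose
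quotient is $(\HH'\otimes K',\star')$. So $\A/s\A$ is a product of copies of
$K'$, and its idempotents lift to a basis of $\A$. Let $e_0$ be the lift of
$sE$. The others satisfy $e_j\equiv e'_j$ modulo $s\LL$.

Each coordinate $x$ of $sE$ in this basis satisfies $x^2-x=O(s^2)$. Hence
$sE-e_0\in s^2\A$. The estimates now follow from $c=c'-E$, from $c',P\in\A$,
and from $\eta(sE,sE)=-s^2$ and $\eta(sE,\A)\subset s^2K'[[s]]$. They show
that the $u_i$ are distinct.
\end{proof}

\subsection{The Givental--Teleman Formula}
We recall the standard theory of semisimple Frobenius manifolds \cite{Du,Gi}.
The $u_i$ are canonical coordinates, that is, $\dd_iu_j=\delta_{ij}$. The
grading operator of a surface has rank two:
\[
\mu(\alpha)=\eta(\alpha,\one)\,P-\eta(\alpha,P)\,\one .
\]
For each $i$ there is a unique linear map
$r^i=\sum_m r^i_mz^m:\HH\otimes K\to K[[z]]$ with $r^i_0(e_j)=\delta_{ij}$ and
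$(z^2\dd_z+u_i)\,r^i(\alpha)=r^i(c\star\alpha)+z\,r^i(\mu\alpha)$. It is the
$i$-th row of the inverse of Givental's $R$-matrix. In our case the equation
reads
\begin{equation}\label{ode}
(z^2\dd_z+u_i-u_j)\,r^i(e_j)=z\,\theta_j\bigl(r^i(P)-p_j\,r^i(\one)\bigr).
\end{equation}
The covector $\theta_i^{1/2}e^{-u_i/z}r^i$ is flat for the quantum connection.
For $j\ne i$ and $\alpha\in\HH\otimes K$ this means that
\begin{equation}\label{flat}
\dd_j\bigl(r^i(\alpha)\bigr)=\lambda_{ij}\,r^i(\alpha)
-z^{-1}r^i(e_j\star\alpha)+r^i(\dd_j\alpha),
\qquad \lambda_{ij}=-\frac{\dd_j\theta_i}{2\theta_i}.
\end{equation}

Teleman's theorem \cite{Te} (see \cite{PPZ} for the explicit formula)
expresses a homogeneous semisimple CohFT with flat identity as a sum of
tautological classes indexed by stable graphs. We need only the term of the
graph without edges.

\begin{thm}[Givental, Teleman]\label{GT}
The class $\Omega^S_{g,n}(\alpha_1,\ldots,\alpha_n)$ lies in
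$R_{g,n}\otimes K$. Modulo $\dd R_{g,n}\otimes K$ it equals
\[
\sum_i\theta_i^{1-g}\exp\Bigl(-\sum_{a\ge1}\sigma^i_a\kappa_a\Bigr)
\prod_{j=1}^n r^i(\alpha_j)(\psi_j),
\quad\text{where}\quad
\sum_{a\ge1}\sigma^i_az^a=\log r^i(\one).
\]
\end{thm}

\begin{lm}\label{integral}
Let $k\ge1$ and $\alpha\in\A$. Then $r^i_m(\alpha)=O(1)$ for $i\ge1$, and
$r^0_m(\alpha)=O(s^m)$.
\end{lm}

\begin{proof}
Equation \eqref{ode} is the recursion
\begin{equation}\label{recursion}
\begin{aligned}
(u_i-u_j)\,r^i_{m+1}(e_j)&=-m\,r^i_m(e_j)
+\theta_j\sum_l(p_l-p_j)\,r^i_m(e_l)\qquad(j\ne i),\\
m\,r^i_m(e_i)&=\theta_i\sum_{l\ne i}(p_l-p_i)\,r^i_m(e_l).
\end{aligned}
\end{equation}
By Lem.~\ref{limit}, all $\theta_j$, $p_j$ and $(u_i-u_j)^{-1}$ are $O(1)$,
and $(u_0-u_j)^{-1}=O(s)$. The lemma follows by induction on $m$.
\end{proof}

\subsection{General Position}
In this subsection $k\ge0$ is arbitrary.

\begin{lm}\label{derivative}
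If $j\ne i$, then $\dd_je_i\in Ke_i+Ke_j$ and
\[
\dd_jp_i=\frac{\theta_j(p_i-p_j)^2}{u_i-u_j}.
\]
\end{lm}

\begin{proof}
For $l\ne i,j$, the constant term of \eqref{flat} for $r^l(e_i)$ is
$0=r^l_0(\dd_je_i)$. This is the first assertion. The constant terms for
$r^i(\one)$ and $r^i(P)$ give $\lambda_{ij}=r^i_1(e_j)$ and
$\dd_jp_i=(p_i-p_j)\,r^i_1(e_j)$. Finally,
$r^i_1(e_j)=\theta_j(p_i-p_j)/(u_i-u_j)$ by \eqref{recursion}.
\end{proof}

\begin{lm}\label{position}
Let $d\ge0$, and let $J$ be any set of $2d+2$ indices. Then the square matrix
with rows
\[
(1,\,u_j,\,\ldots,\,u_j^d,\ p_j,\,p_ju_j,\,\ldots,\,p_ju_j^d),\qquad j\in J,
\]
is invertible.
\end{lm}

\begin{proof}
Take a counterexample with $d$ minimal. There are $A,B\in K[x]$ of degree at
most $d$, not both zero, such that
\begin{equation}\label{AB}
B(u_j)=p_j\,A(u_j),\qquad j\in J.
\end{equation}
Since the $u_j$ are distinct, $A\ne0$. Cancelling a common linear factor would
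lose at most one of the equations \eqref{AB}. By minimality, therefore, $A$
and $B$ are coprime and the larger of their degrees is $d$.

For any index $i$, consider the polynomial
\[
W_i=(x-u_i)(A\,\dd_iB-B\,\dd_iA)-\theta_i(B-p_iA)^2 .
\]
Applying $\dd_i$ to \eqref{AB} and using Lem.~\ref{derivative}, we get
$W_i(u_j)=0$ for $j\in J$, $j\ne i$. If $i\in J$, then $W_i(u_i)=0$ by
\eqref{AB}. As $\deg W_i\le2d+1$, it follows that $W_i=0$. Thus
$C_i=(B-p_iA)/(x-u_i)$ is a polynomial for every $i$, and
\begin{equation}\label{Ci}
A\,\dd_iB-B\,\dd_iA=\theta_i(B-p_iA)\,C_i .
\end{equation}
In particular \eqref{AB} holds for all indices, that is, $B(c)=P\star A(c)$.

The derivation $\dd_\one=\sum_i\dd_i$ sends $u_j$ to $1$ and $p_j$ to $0$.
Applying it to \eqref{AB} and counting roots again gives
$A(\dd_\one B+B_x)=B(\dd_\one A+A_x)$, where the subscript denotes $d/dx$.
Together with the sum of the equations \eqref{Ci}, this yields
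\[
A\Bigl(B_x-\sum_i\theta_ip_iC_i\Bigr)=B\Bigl(A_x-\sum_i\theta_iC_i\Bigr).
\]
Both brackets have degree less than $d$, so both vanish by coprimality.

Suppose that $d\ge1$, and let $a$ and $b$ be the coefficients of $x^d$ in $A$
and $B$. By \eqref{sums}, the coefficients of $x^{d-1}$ in the two brackets
are $(d-1)b$ and $(d+1)a$. Hence $a=0$, $b\ne0$ and $d=1$. So in all cases $A$
is a nonzero constant and $\deg B\le1$. Then $P$ is a linear combination of
$\one$ and $c$. This is impossible, because the component $c_1(S)$ of $c$ in
$H^2(S)$ is not zero.
\end{proof}

\section{Presentation of Tautological Classes via Surfaces}
\label{spanning}

In this section we prove the following theorem.

\begin{thm}\label{span}
Let $S=S_k$ with $k\ge\max(1,2g-4)$. For every $n$ with $2g-2+n>0$, the
classes
\begin{equation}\label{generators}
\pi_*I^S_{g,n+m,\beta}(\alpha_1,\ldots,\alpha_n,P,\ldots,P),
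\qquad \alpha_j\in\HH,\ \beta\in B(S),\ m\ge0,
\end{equation}
span $R_{g,n}/\dd R_{g,n}$.
\end{thm}

These classes are tautological by Thm.~\ref{GT}. From now on we write $r=r^0$
and $w=sz$. By Lem.~\ref{integral}, $r(\alpha)\in K'[[s,w]]$ for
$\alpha\in\A$. We first construct insertions for which this series has a
prescribed leading term.

\begin{lm}\label{insertion}
Let $a\ge1$, and let $J\subset\{1,\ldots,k+2\}$ have $2a$ elements. There is
an element $\alpha\in\bigoplus_{j\in J}K'[[s]]\,e_j$ such that
\[
r(\alpha)=s^{a-1}h,\qquad h\in wK'[[s,w]],\qquad
h\equiv w^a \mod (s,w^{a+1}).
\]
\end{lm}

\begin{proof}
The operator $\D=-su_0-w^2\dd_w$ is a $K'[[s]]$-linear automorphism of
$wK'[[s,w]]$, congruent to $1-w^2\dd_w$ modulo $s$. For $j\ge1$, equation
\eqref{ode} becomes
\[
(\D+su_j)\,r(e_j)=w\,\theta_j\bigl(p_j\,r(\one)-r(P)\bigr).
\]
Hence, for $\alpha=\sum_{j\in J}x_je_j$ with $x_j\in K'[[s]]$,
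\[
r(\alpha)=\sum_{b\ge0}(-s)^b\,\D^{-b-1}
\bigl(M_b\,w\,r(\one)-N_b\,w\,r(P)\bigr),
\]
where $M_b=\sum_jx_j\theta_jp_ju_j^b$ and $N_b=\sum_jx_j\theta_ju_j^b$. By
Lem.~\ref{limit}, and by Lem.~\ref{position} applied to $S'$, the map
$(x_j)\mapsto(M_b,N_b)_{0\le b<a}$ is invertible modulo $s$. It is therefore
invertible over $K'[[s]]$, and we may arrange that
\[
N_b=0,\qquad M_b=\binom{a-1}{b}s^{a-1-b}\qquad(0\le b<a).
\]
The terms with $b\ge a$ are divisible by $s^a$, so
\[
r(\alpha)\equiv s^{a-1}(\D-1)^{a-1}\D^{-a}\bigl(w\,r(\one)\bigr)\pmod{s^a}.
\]
Modulo $s$, the series $\D^{-a}(w\,r(\one))$ begins with $w$, and
$\D-1=-w^2\dd_w$. The leading term is thus
$(-1)^{a-1}(a-1)!\,s^{a-1}w^a$. It remains to rescale $\alpha$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{span}]
For $g\le1$ the quotient is spanned by $1$, and
\[
I^S_{0,n,0}(P,\one,\ldots,\one)=1,\qquad I^S_{1,n,0}(\one,\ldots,\one)=k+3.
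\]
Let $g\ge2$, and suppose that the theorem fails in degree $\delta$. Then there
is a nonzero linear form $\Theta$ on $R_{g,n}$, concentrated in degree
$\delta$, which vanishes on $\dd R_{g,n}$ and on the classes
\eqref{generators}. Choose a monomial
\[
\tau=\prod_{j\in L}\psi_j^{a_j}\prod_{i=1}^\ell\kappa_{b_i},
\qquad L\subset\{1,\ldots,n\},\quad a_j,b_i\ge1,
\]
with $\Theta(\tau)\ne0$ and with $\ell$ as small as possible. By
Lem.~\ref{short},
\begin{equation}\label{length}
\delta+\ell\le g-1.
\end{equation}

For power series $f$ and $f_j$, $j\in L$, in the variable $z$ with
$f(0)\ne0$, write $\log(f/f(0))=\sum_{a\ge1}\sigma_az^a$ and put
\[
X\bigl(f;(f_j)\bigr)=f(0)^{-n}\,\Theta\Bigl(
\exp\Bigl(-\sum_{a\ge1}\sigma_a\kappa_a\Bigr)
\prod_{j\in L}f_j(\psi_j)\prod_{j\notin L}f(\psi_j)\Bigr).
\]
This is a polynomial over $\nc$ in $f(0)^{-1}$ and finitely many coefficients
of the series. It does not change when all of the series are multiplied by the
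same scalar. For $\alpha_i$ and $\gamma_j$ in the span of
$e_1,\ldots,e_{k+2}$, the series $r(\alpha_i)$ have no constant term, and we
define multilinear forms
\[
F_m\bigl(\alpha_1,\ldots,\alpha_m;(\gamma_j)\bigr)=
\frac{\dd^m}{\dd y_1\cdots\dd y_m}\bigg|_{y=0}
X\Bigl(r(\one)+\sum_{i=1}^m y_i\,\frac{r(\alpha_i)}{z};\,
\bigl(r(\gamma_j)\bigr)\Bigr).
\]

First we show that
\begin{equation}\label{small}
F_m=O(s^{2g-2})
\end{equation}
whenever the $m+|L|$ arguments are pairwise distinct idempotents among
$e_1,\ldots,e_{k+2}$. For $m=0$, apply $\Theta$ to Thm.~\ref{GT}, with
$\gamma_j$ inserted at $j\in L$ and $\one$ elsewhere. The sum is zero by the
choice of $\Theta$. Its term with $i=0$ is $\theta_0^{1-g}F_0$, and its other
terms are $O(1)$ by Lem.~\ref{limit} and Lem.~\ref{integral}. Since
$\theta_0=O(s^2)$, this gives \eqref{small}.

Now let $e_l$, $l\ge1$, be different from all of the arguments of $F_m$, and
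differentiate by means of \eqref{flat}. The terms with $\lambda_{0l}$ cancel
because $X$ is invariant under scaling. The product of $e_l$ with each
argument is zero, while $e_l\star\one=e_l$. Therefore
\[
\dd_lF_m\bigl(\alpha_1,\ldots,\alpha_m;(\gamma_j)\bigr)
=-F_{m+1}\bigl(\alpha_1,\ldots,\alpha_m,e_l;(\gamma_j)\bigr)
+\sum F_m(\ldots,\dd_le_i,\ldots),
\]
where the sum runs over all $m+|L|$ arguments $e_i$. As $e_l\in\LL$, the
derivation $\dd_l$ preserves both $s^{2g-2}K'[[s]]$ and $\A$. By
Lem.~\ref{derivative}, $\dd_le_i$ is then a $K'[[s]]$-combination of $e_i$ and
$e_l$. So the last sum is a $K'[[s]]$-combination of values of $F_m$ on
distinct idempotents, and \eqref{small} follows by induction on $m$.

Next we choose the arguments. By \eqref{length},
\[
\sum_{i=1}^\ell2(b_i+1)+\sum_{j\in L}2a_j=2(\delta+\ell)\le2g-2\le k+2.
\]
We may thus apply Lem.~\ref{insertion} on pairwise disjoint sets of indices,
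with $a=b_i+1$ to obtain $\alpha_i$ and with $a=a_j$ to obtain $\gamma_j$. By
multilinearity, \eqref{small} holds for
$F=F_\ell(\alpha_1,\ldots,\alpha_\ell;(\gamma_j))$.

Finally we compute the leading term of $F$. We have
\[
z^{-1}r(\alpha_i)=s^{b_i+1}v_i,\qquad r(\gamma_j)=s^{a_j-1}h_j,
\]
where $v_i,h_j\in wK'[[s,w]]$ begin modulo $s$ with $w^{b_i}$ and $w^{a_j}$.
Since $\Theta$ is concentrated in degree $\delta$, passing from the variable
$z$ to $w=sz$ contributes a factor $s^\delta$. Hence $F=s^\nu G$, where
\[
\nu=\delta+\sum_i(b_i+1)+\sum_{j\in L}(a_j-1)=2\delta+\ell-|L|,
\]
and $G=O(1)$ is the coefficient of $y_1\cdots y_\ell$ in
$X(r(\one)+\sum y_iv_i;(h_j))$, computed in the variable $w$.

Modulo $s$, the leading terms of the $v_i$ and $h_j$ already account for the
whole degree $\sum b_i+\sum a_j=\delta$. We may therefore replace $r(\one)$,
$v_i$ and $h_j$ by $1$, $w^{b_i}$ and $w^{a_j}$. The class to which $\Theta$
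is applied is then $(-1)^\ell\tau$ plus monomials of smaller length. By the
minimality of $\ell$,
\[
F=(-1)^\ell\,\Theta(\tau)\,s^\nu+O(s^{\nu+1}).
\]
If $\delta=0$, then $\nu=0<2g-2$. If $\delta>0$, then $\ell+|L|>0$, and
\eqref{length} gives $\nu\le2g-2-\ell-|L|<2g-2$. Both cases contradict
\eqref{small}.
\end{proof}

\section{Reconstruction from Primary Invariants}
\label{reconstruction}

In this section we turn the presentation of Thm.~\ref{span} into a recursion,
and examine how small the auxiliary factor can be.

\subsection{The Recursion}

\begin{thm}\label{main}
Let $g\ge0$ and $S=S_k$ with $k\ge\max(1,2g-4)$.
\begin{enumerate}
\item[(a)] Let $\Omega$ be a CohFT with flat identity. Each tautological
correlator of $\Omega$ of genus at most $g$ is a finite linear combination of
products of primary correlators of $\Omega\otimes S$ of genus at most $g$,
contracted with $\eta^{-1}$. The coefficients are rational and do not depend
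on $\Omega$.
\item[(b)] Let $V$ be a smooth, projective variety. All intersection numbers
of $V$ of genus at most $g$ are determined by the primary Gromov--Witten
invariants of $V\times S$ of genus at most $g$.
\end{enumerate}
If $g\le1$, the factor $S$ may be omitted.
\end{thm}

\begin{proof}
Let $h\le g$, and let $\tau\in R_{h,n}$ be one of the generators from
Sec.~\ref{taut}. We use induction on $3h-3+n$. By Thm.~\ref{span}, $\tau$ is a
linear combination of classes \eqref{generators} and decorated boundary
strata. All of these may be taken to be rational classes, so the coefficients
may be taken in $\nq$.

By the projection formula, the integral of
$\Omega_{h,n}(\gamma_1,\ldots,\gamma_n)$ against a class \eqref{generators} is
\[
\int_{\M_{h,n+m}}\Omega_{h,n+m}(\gamma_1,\ldots,\gamma_n,\one,\ldots,\one)\,
I^S_{h,n+m,\beta}(\alpha_1,\ldots,\alpha_n,P,\ldots,P).
\]
This is a primary correlator of $\Omega\otimes S$. The integral against a
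decorated boundary stratum is a contraction of tautological correlators at the
vertices. Their moduli spaces have genus at most $h$ and smaller dimension.
This proves (a). Part (b) follows from (a), the product formula
\eqref{product} and Lem.~\ref{reduce}. For $h\le1$ the class $1$ spans
$R_{h,n}/\dd R_{h,n}$, and the same induction works without $S$.
\end{proof}

\begin{crl}
Let $W=V\times S_k$ with $k\ge\max(1,2g-4)$. The intersection numbers of $W$
of genus at most $g$ are determined by the primary invariants of $W$ of genus
at most $g$.
\end{crl}

\begin{proof}
The Gromov--Witten classes of $S_k$ are tautological and independent of $V$.
By \eqref{product}, the tautological correlators of $W$ are therefore
tautological correlators of $V$. Now apply Thm.~\ref{main}(a) to $V$ and
Lem.~\ref{reduce} to $W$.
\end{proof}

\subsection{The Size of the Auxiliary Factor}

\begin{df}
A collection of smooth, projective varieties is \emph{sufficient up to genus
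$g$} if, for CohFTs $\Omega$ with flat identity, the primary correlators of
genus at most $g$ of all $\Omega\otimes Y$, with $Y$ in the collection,
determine the tautological correlators of $\Omega$ of genus at most $g$.
\end{df}

\begin{thm}\label{sharp}
\leavevmode
\begin{enumerate}
\item[(a)] The point and all curves together are not sufficient up to genus
$g$ for any $g\ge2$.
\item[(b)] No single variety $Y$ is sufficient up to every genus.
\item[(c)] If $Y$ has only even cohomology, of total dimension $b$, and is
sufficient up to genus $g$, then $g\le\frac32\,b(b+1)$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the construction of \cite[Sec.~1]{PZ}, in the ungraded form given at
the end of that section. Let $\xi\in H^\bullet(\M_{g,n})$ have positive even
degree and restrict to zero on every boundary divisor. The construction gives
two CohFTs with flat identity on the same even vector space, which has a basis
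containing $\one,v_1,\ldots,v_n$. Their difference is $\pi^*\xi$ on
$(v_1,\ldots,v_n,\one,\ldots,\one)$ in genus $g$, is extended to the
permutations of these tuples by equivariance, and is zero on all other tuples
of basis vectors and in all other genera.

Take for $\xi$ the Poincar\'e dual of a homology class
$Z\in H_{2\delta}(\MM_{g,n})$ of the open moduli space. The two theories have
different tautological correlators if some polynomial in the $\psi$ classes is
nonzero on $Z$. After tensoring with $Y$ they have the same primary
correlators, in all genera, provided that
\begin{equation}\label{blind}
\int_Z\pi_*I^Y_{g,n+m,\beta}(\alpha_1,\ldots,\alpha_{n+m})=0
\qquad\text{for all } m,\ \beta,\ \alpha_j.
\end{equation}

For (a), let $Z$ be the fiber of $\M_{2,1}\to\M_2$ over a smooth curve. Then
$\int_Z\psi_1\ne0$. The push forward in \eqref{blind} vanishes if a forgotten
insertion has degree less than $2$. This settles the case of a point, for
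which the class with $m=0$ is $1$. If $Y$ is a curve of genus $h$, the divisor
equation reduces \eqref{blind} to the case $m=0$. By \eqref{degree},
$I^Y_{2,1,d}(\alpha_1)$ has real degree $|\alpha_1|+2-4d(1-h)$. This equals
$2$ only if $|\alpha_1|=0$. The class is then pulled back from $\M_2$ and
vanishes on $Z$.

For (b) and (c), suppose that a nontrivial irreducible representation $\rho$
of the symmetric group on $n$ letters does not occur in the graded tensor
power $H^\bullet(Y)^{\otimes n}$. The coinvariant algebra is the regular
representation, so $\rho$ occurs in $\nc[\psi_1,\ldots,\psi_n]$ in some degree
$\delta$ with $0<\delta\le\binom n2$. If $g\ge3\delta+1$, the monomials of
degree $\delta$ in the $\psi$ classes are linearly independent in
$H^{2\delta}(\MM_{g,n})$, by \cite{Lo} with the stable range of \cite{Bo}.
Hence there is a $\rho$-isotypic class $Z$ on which one of them is nonzero.
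The class in \eqref{blind} depends equivariantly on
$\alpha_1\otimes\cdots\otimes\alpha_n$. It therefore has no $\rho$-component,
and \eqref{blind} holds.

Let $b=\dim H^\bullet(Y)$. The dimensions of the irreducible representations
add up to at least $\sqrt{n!}$, so such a $\rho$ exists as soon as
$\sqrt{n!}>b^n$. This proves (b). If the cohomology is even, we may take
$n=b+1$ and the sign representation. This proves (c).
\end{proof}

\begin{rem}
For $g\ge3$, the least $k$ for which $S_k$ is sufficient up to genus $g$ thus
lies between $\sqrt{2g/3}-4$ and $2g-4$. The theories used in the proof are
not claimed to come from varieties.
\end{rem}

\subsection{Genus Two: An Example}
Let $g=2$ and $k=1$. The small quantum cohomology of $\CP{2}$ is semisimple,
so Lem.~\ref{limit}, Thm.~\ref{GT} and Lem.~\ref{integral} remain valid at
$t=0$. From \eqref{recursion} and \eqref{sums} one finds
$r^0_1(\one)=s+O(s^2)$ and $r^0_1(sE)=O(s^3)$. Modulo the boundary, the part
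of $\Omega^S_{2,n}(E,\one,\ldots,\one)$ of complex degree one is therefore
\[
s^{-2}(\kappa_1-\psi_2-\cdots-\psi_n)+O(s^{-1}).
\]
On the other hand, by \eqref{degree} it is a finite sum over the classes
$\beta$ with $c_1(S_1)\cdot\beta=2$, and the coefficient of $s^{-2}$ comes
from $\beta=2E$. Since $\kappa_1$ is a boundary class on $\M_2$ \cite{Mu}, we
obtain
\[
\psi_1\equiv I^{S_1}_{2,n,2E}(E,\one,\ldots,\one)\pmod{\dd R_{2,n}}.
\]
Hence, for every smooth, projective $V$, the number
\[
\int_{\M_{2,n}}I^V_{2,n,\beta}(\gamma_1,\ldots,\gamma_n)\,\psi_1
\]
equals the primary invariant
\[
\bigl\langle\gamma_1\otimes E,\ \gamma_2\otimes\one,\ \ldots,\
\gamma_n\otimes\one\bigr\rangle^{V\times S_1}_{2,(\beta,2E)}
\]
plus the contributions of the boundary divisors, which are linear or quadratic
in the primary invariants of $V$.

\end{document}
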